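\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newcommand{\len}[1]{\lVert #1 \rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sX}{\mathrm{X}}
\newcommand{\sS}{\mathrm{S}}
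\newcommand{\sE}{\mathrm{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\rW}{\mathfrak{w}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\crH}{\mathscr{H}}

\begin{document}

\title[Power savings for Hecke--Maass forms]{Power savings for the $L^p$ norms of Hecke--Maass forms on semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a power saving over Sarnak's local bound for the sup-norm of a Hecke--Maass form on a compact irreducible congruence quotient of any symmetric space of noncompact type, uniformly in the spectral parameter. For compact quotients, this removes the quasi-split hypothesis from a theorem of Marshall. When the symmetric space is irreducible and the parameter is regular, we also save a power over the bounds of Sogge and Marshall for every $L^p$ norm with $2<p\leq\infty$, including the critical one, and for restrictions to maximal flats. The Hecke returns that obstruct amplification come from a reductive subgroup. We regard them as a Hecke operator on that subgroup, diagonalize it, and subtract it from the amplifier.
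\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Estimates for spherical functions limit how strongly a joint eigenfunction on a locally symmetric space can concentrate. Sarnak \cite{Sar} bounded the sup-norm, and Marshall \cite{M1} bounded the $L^p$ norms and the restrictions to maximal flats. Li \cite{Li} made the $L^2$ restriction bound uniform in the spectral parameter for $\SL(3,\R)$. These bounds are called local, because they use no global feature of the quotient. Since the work of Iwaniec and Sarnak \cite{IS}, a central question has been whether Hecke--Maass forms beat them by a power. In this paper, we treat this question for compact quotients of arbitrary semisimple groups.

\subsection{Notations}

Let $\bG\subseteq\SL_m$ be a connected, simply connected algebraic group over $\Q$ which is almost simple and anisotropic over $\Q$. Groups over number fields are included by restriction of scalars. We assume that $G=\bG(\R)$ is noncompact. Fix a compact open subgroup $K_f\subseteq\bG(\A_f)$ and put $\Gamma=\bG(\Q)\cap K_f$. By strong approximation, the compact space $\Gamma\backslash G$ equals $\bG(\Q)\backslash\bG(\A)/K_f$.

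The letter $q$ denotes a prime. Fix $q_0$ so that, for $q>q_0$, the group $K_q=\bG(\Q_q)\cap\SL_m(\Z_q)$ is hyperspecial and is a direct factor of $K_f$. A \emph{Hecke eigenfunction} is an element of $L^2(\Gamma\backslash G)$ on which the spherical Hecke algebra of $\bG(\Q_q)$ acts by scalars for every $q>q_0$. We are free to increase $q_0$.

Fix an Iwasawa decomposition $G=KAN$, with projection $\mathrm H:G\to\fa$ and Cartan decomposition $\fg=\fk+\fs$. The Killing form gives an inner product on $\fs$, and we identify $\fa^*$ with $\fa$. Let $\Delta^+$ be the set of positive restricted roots, $m_\alpha$ their multiplicities, $\rho=\frac12\sum m_\alpha\alpha$, and $\rW$ the Weyl group. Put
\[
\sS=G/K,\quad \sX=\Gamma\backslash\sS,\quad n=\dim\sS,\quad r=\dim\fa,\quad d=n-r=\sum_{\alpha\in\Delta^+}m_\alpha .
\]
The spherical functions are
\[
\varphi_\lambda(g)=\int_K e^{\ip{\iu\lambda-\rho}{\mathrm H(gk)}}dk,\qquad \lambda\in\fa_\C .
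\]
A \emph{Hecke--Maass form} with spectral parameter $\lambda$ is a Hecke eigenfunction $\psi\in C^\infty(\sX)$ with $\len{\psi}_2=1$ which has the same eigenvalues as $\varphi_\lambda$ under the invariant differential operators. We write
\[
t=2+\len{\lambda},\qquad \Omega_0(\lambda)=\prod_{\alpha\in\Delta^+}(1+|\ip{\alpha}{\lambda}|)^{m_\alpha}.
\]
Fix a small $c_0>0$. We call $\lambda$ \emph{regular} if $|\ip{\alpha}{\lambda}|\geq c_0\len{\lambda}$ for all $\alpha\in\Delta^+$. In rank one this is no restriction. Implicit constants and the exponents $\delta$ may depend on $\bG,K_f,q_0,c_0$, but never on the eigenfunction.

\subsection{Main results}

The local bound for the sup-norm is $\len{\psi}_\infty\lesssim\Omega_0(\lambda)^{1/2}\lesssim t^{d/2}$. Our first theorem improves it with no condition on $G$ or on $\lambda$.

\begin{theorem}\label{thm-sup}
There is $\delta>0$ such that every Hecke--Maass form on $\sX$ satisfies
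\[
\len{\psi}_{L^\infty(\sX)}\lesssim \Omega_0(\lambda)^{1/2}\,t^{-\delta}.
\]
\end{theorem}

Now let $\sS$ be irreducible and $\lambda$ regular. The local bound for $\len{\psi}_p$ is $t^{\sigma(p)}$, up to a logarithm at $p=p_c$, where
\[
p_c=\frac{2(n+r)}{n-r},\qquad
\sigma(p)=\begin{cases}\frac d2\left(\frac12-\frac1p\right), & 2\leq p\leq p_c,\\[2pt] \frac d2-\frac np, & p_c\leq p\leq\infty.\end{cases}
\]
It is due to Sogge \cite{Sog} in rank one and to Marshall \cite[Theorem 1.1]{M1} in general.

\begin{theorem}\label{thm-Lp}
Suppose that $\sS$ is irreducible, and let $2<p\leq\infty$. There is $\delta>0$ such that every Hecke--Maass form with regular parameter satisfies
\[
\len{\psi}_{L^p(\sX)}\lesssim_p t^{\sigma(p)-\delta}.
\]
\end{theorem}

The restriction bounds of \cite[Theorem 1.2]{M1} improve in the same way.

\begin{theorem}\label{thm-flat}
Suppose that $\sS$ is irreducible and $n>2$. There is $\delta>0$ such that, for every unit ball $\sE$ in a maximal flat of $\sS$, every $2\leq p\leq\infty$ and every Hecke--Maass form with regular parameter,
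\[
\len{\psi}_{L^p(\sE)}\lesssim t^{\max(d/4,\;d/2-r/p)-\delta}.
\]
\end{theorem}

For $\sS=\SL(3,\R)/\SO(3)$ and $p=2$, the right side is $t^{3/4-\delta}$. The bound of \cite[Theorem 1.2]{Li}, which needs no Hecke operators, is $t^{3/4}$ for these parameters.

All three theorems rest on one arithmetic statement. We say that a subset of $G$ has \emph{complexity} at most $D$ if it is defined by a Boolean combination of sign conditions on at most $D$ real polynomials of degree at most $D$ in the matrix entries.

\begin{theorem}\label{thm-nc}
Let $\omega\subseteq G$ be compact and let $D\geq1$. There is $\delta>0$ such that, for every Hecke eigenfunction $\phi\in L^2(\Gamma\backslash G)$ and every set $\cN\subseteq\omega$ of complexity at most $D$,
\[
\int_{\cN}|\phi(g)|^2dg\lesssim_{\omega,D}\vol(\cN)^\delta\len{\phi}_2^2 .
\]
\end{theorem}

Here $\phi$ need not be $K$-invariant or satisfy any differential equation. We do not compute the exponents $\delta$, and we do not treat noncompact quotients.

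\subsection{Strategy}

To show that $\phi$ has little mass on $\cN$, one shows that each of many primes forces comparable mass onto Hecke translates of $\cN$, and that these translates are nearly disjoint. Disjointness fails when $\cN$ is nearly stable under a rational subgroup $\bH$. The usual amplifier bounds the contribution of $\bH(\Q)$ as an error term, which requires $\bH$ to be small in $\bG$.

We keep this contribution. The part of a Hecke operator that moves points within an $\bH(\A)$-orbit is a Hecke operator on $\bH$. After the spectral decomposition for $\bH(\Q_q)$ it becomes a scalar, which can be subtracted. The amplifier then depends on a representation of $\bH(\Q_q)$ as well as on $\phi$.

It remains to show that an amplifier exists for every pair of spherical unitary representations of $\bG(\Q_q)$ and $\bH(\Q_q)$. This is Theorem \ref{thm-local}. We let $q\to\infty$, so that a failure becomes an identity between Weyl characters of two Levi subgroups. Unitarity of the representation of $\bH(\Q_q)$ rules the identity out. No classification of the subgroups $\bH$ is needed.

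Right translations commute with the Hecke operators, so Theorem \ref{thm-nc} applies to a wave packet transform of $\psi$. This gives Theorems \ref{thm-sup} and \ref{thm-flat}. At the exponent $p_c$ we use the asymptotics of spherical functions to reduce the problem to cancellation in integrals of $|\psi|^2$ against oscillating phases. Theorem \ref{thm-nc} supplies this cancellation as well.

\subsection{Relevant results}

Power savings for the sup-norm were obtained by Iwaniec and Sarnak \cite{IS} for arithmetic surfaces, by Blomer and Pohl \cite{BP} for $\mathrm{Sp}_4$, by Blomer and Maga \cite{BM} for $\mathrm{PGL}_n(\R)$, and by Maga and Z\'abr\'adi \cite{MZ} for $\mathrm{PGL}_n(\C)$. The closest result is due to Marshall \cite{M2}. It requires the group at some real place to be quasi-split and not isogenous to a product of odd special unitary groups, and it imposes a balance condition on $\lambda$. Unlike Theorem \ref{thm-sup}, it also covers compact subsets of noncompact quotients. Marshall explains there why his hypothesis is close to necessary for the usual amplifier. The same Hecke returns produce the power growth found by Rudnick and Sarnak \cite{RS} and by Brumley and Marshall \cite{BrM}. Recently, de Faveri and Shem-Tov \cite{dFS} amplified away from a non-tempered subgroup for a family of lifts on hyperbolic $4$-manifolds.

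For $p\leq p_c$, the power savings that we know of concern spaces of rank one and small dimension. See Marshall \cite{M3} and Hou and Huang \cite{HH} for compact surfaces, and Hou \cite{Hou} for $\mathrm U(2,1)$. The paper \cite{M3} also treats geodesic restrictions in the case $n=2$, which is omitted from Theorem \ref{thm-flat}. Without Hecke operators, logarithmic gains were proved by Blair and Sogge \cite{BS} at the critical exponent for the Laplacian, and by Lutsko \cite{Lu} for the sup-norm in higher rank. For recent work on the local estimates themselves, see \cite{BMMP,HHH}.

Several ingredients of our proof have earlier sources. The propagation of mass to Hecke neighbors goes back to \cite{RS}, Bourgain and Lindenstrauss \cite{BL}, and Silberman and Venkatesh \cite{SV}. Shem-Tov and Silberman \cite{SS} use a qualitative induction on the dimension of a subvariety. The choice of a scale at which the returns stabilize appears in \cite{BM,M2}. The dyadic decomposition in Section \ref{sec-app} is taken from \cite{M1}, and the use of level sets at $p_c$ follows \cite{BS}. The final Cauchy--Schwarz step is related to an argument of Mockenhaupt and Tao \cite{MT} over finite fields.

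\subsection{Organization of the paper}

Section \ref{sec-tools} collects facts about Satake parameters. Section \ref{sec-local} constructs the local amplifier. Section \ref{sec-orbit} turns it into a mass inequality for closed orbits. Section \ref{sec-nc} proves Theorem \ref{thm-nc}. Section \ref{sec-app} deduces Theorems \ref{thm-sup}, \ref{thm-Lp} and \ref{thm-flat}.

\section{Terminology and tools from $q$-adic groups}\label{sec-tools}

An \emph{exponential polynomial} on a lattice is a finite sum of products of a polynomial and a $\C^\times$-valued character. The characters that occur, and their coefficients, are uniquely determined. An exponential polynomial on $\Z$ that vanishes at all large integers is zero. Restricting to arithmetic progressions, we see that an exponential polynomial on any lattice is determined by its values in a nonempty open cone.

Let $H$ be a split connected reductive group over $\Z_q$. Let $\Lambda$ be the cocharacter lattice of a split maximal torus, $\Lambda^+$ the set of dominant cocharacters, $W$ the Weyl group, $w_0$ its longest element, and $\rho_H$ the half sum of the positive roots. We give $H(\Z_q)$ volume one. The spherical Hecke algebra has the basis
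\[
\tau_\mu=q^{-\ip{\rho_H}{\mu}}\,1_{H(\Z_q)\mu(q)H(\Z_q)},\qquad\mu\in\Lambda^+ .
\]
With $f^*(g)=\overline{f(g^{-1})}$, we have $\tau_\mu^*=\tau_{\mu^*}$, where $\mu^*=-w_0\mu$.

The characters of this algebra are the maps $f\mapsto\hat f(z)$. Here $\hat f$ is the Satake transform, and the parameter $z\in\Hom(\Lambda,\C^\times)$ is taken modulo $W$. We write $z^\mu$ for $z(\mu)$. We always choose $z$ \emph{dominant}, which means that $|z^{\beta^\vee}|\geq1$ for all positive roots $\beta$. Put $P_\mu^H=\hat\tau_\mu$, and let $\chi_\mu$ be the irreducible character of the dual group with highest weight $\mu$. For a fixed root datum, the formulas of Macdonald and Lusztig--Kato (see \cite[Sections 3 and 4]{Gr}) give
\begin{equation}\label{eq:mac}
P^H_\mu=\chi_\mu+\sum_{\kappa<\mu}O_\mu(q^{-1})\chi_\kappa .
\end{equation}
It follows that
\begin{equation}\label{eq:prod}
\tau_\mu*\tau_\mu^*=\sum_{\kappa\leq\mu+\mu^*}O_\mu(1)\tau_\kappa .
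\end{equation}

Let $I$ be a set of simple roots and $W_I$ the group generated by their reflections. Put $w\cdot\mu=w(\mu+\rho^\vee)-\rho^\vee$, where $\rho^\vee$ is the half sum of the positive coroots. For every $\mu\in\Lambda$, the quotient
\[
\chi^I_\mu(u)=\frac{\sum_{w\in W_I}\sgn(w)u^{w\cdot\mu}}{\sum_{w\in W_I}\sgn(w)u^{w\cdot0}}
\]
is a Laurent polynomial in $u\in\Hom(\Lambda,\C^\times)$. For fixed $u$, it is an exponential polynomial in $\mu$ whose characters lie in $W_Iu$. When the denominator vanishes, this follows from l'H\^opital's rule. Its value at $\mu=0$ is $1$.

\begin{lemma}\label{lem-limit}
Fix the root datum. Consider a sequence of primes $q\to\infty$ and dominant parameters $z$ such that $z^{-\beta^\vee}$ converges for each simple root $\beta$. Let $I$ be the set of $\beta$ for which the limit is nonzero. Let $u\in\Hom(\Lambda,\C^\times)$ satisfy $u^{\beta^\vee}=\lim z^{\beta^\vee}$ for $\beta\in I$. Then
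\[
\lim z^{-\mu}P^H_\mu(z)=u^{-\mu}\chi^I_\mu(u),\qquad\mu\in\Lambda^+ .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:mac} and dominance, we may replace $P^H_\mu$ by $\chi_\mu$. The function $z^{-\mu}\chi_\mu(z)$ is a polynomial in the numbers $z^{-\beta^\vee}$. Only the weights that differ from $\mu$ by coroots of $I$ survive in the limit. Their weight spaces form the irreducible representation of highest weight $\mu$ of the Levi subgroup attached to $I$.
\end{proof}

We call $z$ \emph{unitary} if the irreducible spherical representation with parameter $z$ is unitarizable. For each $q$, the unitary parameters form a compact set. They satisfy $\bar z^{-1}\in Wz$, so a dominant unitary $z$ has $|z|^{-1}=w_0|z|$. In particular, $|z^{\mu^*}|=|z^\mu|$, and $|z^\mu|=1$ when $\mu$ is central.

The next lemma is known as the fundamental parallelepiped bound; see \cite{Ci,JLLM}. We recall the usual deformation argument.

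\begin{lemma}\label{lem-fpp}
If $z$ is dominant and unitary, then $|z^{\beta^\vee}|\leq q$ for every simple root $\beta$.
\end{lemma}

\begin{proof}
Suppose that the set $\Sigma$ of simple roots with $|z^{\beta^\vee}|>q$ is nonempty. It is stable under $-w_0$. Let $\varpi$ be the sum of the corresponding fundamental weights, and put $z_x=zq^{x\varpi}$ for $x\geq0$. Write $\bar z^{-1}=wz$. Then $w_0w$ fixes $|z|$, so it is a product of simple reflections outside $\Sigma$, and it fixes $\varpi$. Hence $w\varpi=-\varpi$ and $\bar z_x^{-1}=wz_x$.

Let $M$ be the Levi subgroup whose simple roots are those outside $\Sigma$. Let $\sigma_x$ and $\sigma_x^M$ be the irreducible spherical representations of $H(\Q_q)$ and $M(\Q_q)$ with parameter $z_x$. By the Langlands classification, $\sigma_x$ is the image of the standard intertwining operator between the representations induced from $\sigma_x^M$ through two opposite parabolic subgroups. This operator is a quotient of an operator between principal series. The latter is a product of rank one operators attached to the positive roots $\gamma$ outside $M$, and each factor is bijective because $|z_x^{\gamma^\vee}|>q$. So $\sigma_x$ is the full induced representation. As $\sigma_x^M$ is an unramified twist of $\sigma_0^M$, the number $\dim\sigma_x^U$ is independent of $x$ for every open subgroup $U\subseteq H(\Z_q)$.

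The form $(f_1,f_2)\mapsto\widehat{f_2^**f_1}(z_x)$ on $C_c(U\backslash H(\Q_q)/H(\Z_q))$ is Hermitian, is continuous in $x$, and has rank $\dim\sigma_x^U$. Its positive and negative indices are lower semicontinuous and have constant sum, so they are constant. Thus every $z_x$ is unitary. This contradicts compactness.
\end{proof}

\section{Properties of the functional $m_z$}\label{sec-local}

In this section only, $G$ denotes a split semisimple group over $\Z_q$. Let $H\neq G$ be a closed, split, connected reductive subgroup scheme, with split maximal tori $T_H\subseteq T$. We call $(G,H)$ a \emph{standard pair}. Its \emph{type} consists of the two based root data and the inclusion $\Lambda_H\subseteq\Lambda$ of cocharacter lattices. The quotient $\Lambda/\Lambda_H$ is torsion free. We write $\Phi,\Phi_H$ for the root systems, and $W,\tau_\mu$ refer to $G$.

For a parameter $z$ of $H$ and a spherical Hecke function $f$ on $G(\Q_q)$, put
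\[
m_z(f)=\widehat{f|_H}(z).
\]
The Cartan decompositions of the two groups give
\begin{equation}\label{eq:mz}
m_z(\tau_\mu)=\sum_{\nu\in W\mu\cap\Lambda_H^+}q^{\ip{\rho_H}{\nu}-\ip{\rho_G}{\mu}}P^H_\nu(z).
\end{equation}
The following theorem says that $m_z$ stays away from every unitary character of the Hecke algebra of $G$.

\begin{theorem}\label{thm-local}
For each type there are $c>0$ and a finite set $\Xi\subseteq\Lambda^+$ with the following property. If $q$ is sufficiently large, and $s,z$ are unitary parameters of $G,H$ respectively, then some $\mu\in\Xi$ satisfies
\begin{equation}\label{eq:local}
|P^G_\mu(s)-m_z(\tau_\mu)|^2\geq c\,\bigl(1+|m_z(\tau_\mu*\tau_\mu^*)|\bigr).
\end{equation}
\end{theorem}

\begin{proof}
Otherwise there is a sequence of triples $(q,s,z)$ with $q\to\infty$ such that, for each fixed $\mu\in\Lambda^+$,
\begin{equation}\label{eq:fail}
|P^G_\mu(s)-m_z(\tau_\mu)|^2=o\bigl(1+|m_z(\tau_\mu*\tau_\mu^*)|\bigr).
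\end{equation}
We pass to subsequences freely. By Lemma \ref{lem-limit}, for dominant $\mu$ and $\nu$ we have
\[
s^{-\mu}P^G_\mu(s)\to E_G(\mu):=u^{-\mu}\chi^J_\mu(u),\qquad
z^{-\nu}P^H_\nu(z)\to E_H(\nu):=v^{-\nu}\chi^I_\nu(v).
\]
Here $J$ is the set of simple roots $\alpha$ of $G$ for which $s^{\alpha^\vee}$ stays bounded, and $I$ is the analogous set for $H$ and $z$. The functions $E_G,E_H$ are exponential polynomials on $\Lambda,\Lambda_H$, and $E_G(0)=E_H(0)=1$.

\medskip

(1). For $\nu\in\Lambda_H^+$, let $\nu^+$ be its $W$-conjugate in $\Lambda^+$, and put
\[
e(\nu)=q^{\ip{\rho_H}{\nu}-\ip{\rho_G}{\nu^+}}z^\nu s^{-\nu^+},\qquad l(\nu)=\ip{2\rho_G}{\nu^+}.
\]
We use the same formula for $l$ on $\Lambda^+$. Then \eqref{eq:mz} becomes
\begin{equation}\label{eq:mz2}
s^{-\mu}m_z(\tau_\mu)=\sum_{\nu\in W\mu\cap\Lambda_H^+}e(\nu)\,z^{-\nu}P^H_\nu(z).
\end{equation}
We show that each $e(\nu)$ stays bounded.

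On each of the finitely generated monoids $\Lambda_H^+\cap w\Lambda^+$, the function $e$ is multiplicative and $l$ is additive. Also $l(\nu)>0$ for $\nu\neq0$. Let $R\geq1$ be the least number such that $|e(\nu)|\leq R^{l(\nu)}$ for all $\nu$. It is determined by finitely many generators.

For dominant $\kappa\leq\mu+\mu^*$ we have $l(\kappa)\leq2l(\mu)$ and $1\leq|s^\kappa|\leq|s^\mu|^2$. So \eqref{eq:prod} and \eqref{eq:mz2} give $1+|m_z(\tau_\mu*\tau_\mu^*)|\lesssim_\mu R^{2l(\mu)}|s^\mu|^2$. By \eqref{eq:fail},
\begin{equation}\label{eq:compare}
s^{-\mu}m_z(\tau_\mu)=E_G(\mu)+o(R^{l(\mu)}),\qquad\mu\in\Lambda^+ .
\end{equation}

Suppose that $R\to\infty$. We may assume that $|e(\nu_0)|=R^{l(\nu_0)}$ for a fixed $\nu_0\neq0$, and that $c_\nu=\lim e(\nu)R^{-l(\nu)}$ exists for each $\nu\in W\nu_0\cap\Lambda_H^+$. Take $\mu=j\nu_0^+$ in \eqref{eq:compare} and divide by $R^{l(\mu)}$. In the limit,
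\[
\sum_{\nu\in W\nu_0\cap\Lambda_H^+,\ c_\nu\neq0}c_\nu^j\,E_H(j\nu)=0,\qquad j\geq1 .
\]
The left side is an exponential polynomial in $j$, so it also vanishes at $j=0$. But its value there is the number of terms, and $c_{\nu_0}\neq0$. Hence $R$ is bounded, and \eqref{eq:compare} gives
\begin{equation}\label{eq:limit}
\lim s^{-\mu}m_z(\tau_\mu)=E_G(\mu),\qquad\mu\in\Lambda^+ .
\end{equation}

\medskip

(2). If $\Lambda_H$ has smaller rank than $\Lambda$, then the sum \eqref{eq:mz} is empty for all $\mu$ in some open cone. By \eqref{eq:limit}, $E_G$ vanishes identically, which contradicts $E_G(0)=1$. Therefore $\Lambda_H=\Lambda$ and $\Phi_H\subsetneq\Phi$.

For strictly dominant $\mu$, the terms of \eqref{eq:mz2} are $\nu=w\mu$, where $w$ runs over the elements with $w\Lambda^+\subseteq\Lambda_H^+$. For such $w$, the map $e_w(\mu)=e(w\mu)$ extends from $\Lambda^+$ to a character of $\Lambda$. By (1), we may assume that it converges on $\Lambda^+$. If the limit vanishes at some $\mu_1$, then it vanishes at every strictly dominant $\mu$, because $j\mu-\mu_1$ is dominant for large $j$. Otherwise $e_w$ converges to a character $e_w^0$ of $\Lambda$. Let $W'$ be the set of $w$ of the second kind. Then
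\[
E_G(\mu)=\sum_{w\in W'}e_w^0(\mu)E_H(w\mu)
\]
for strictly dominant $\mu$, and hence for all $\mu\in\Lambda$. Taking $\mu=0$ gives $|W'|=1$.

After conjugating $H$ by an element of $W$, we may assume that $W'=\{1\}$. Then $\Phi_H^+\subseteq\Phi^+$, and
\begin{equation}\label{eq:e0}
e^0(\mu)=\lim q^{\ip{\rho_H-\rho_G}{\mu}}z^\mu s^{-\mu}\in\C^\times,\qquad E_G(\mu)=e^0(\mu)E_H(\mu)
\end{equation}
for all $\mu\in\Lambda$. For a simple root $\beta$ of $H$, this gives
\begin{equation}\label{eq:height}
|z^{\beta^\vee}|\asymp q^{\ip{\rho_G}{\beta^\vee}-1}|s^{\beta^\vee}| .
\end{equation}
The number $\ip{\rho_G}{\beta^\vee}$ is the height of $\beta^\vee$ as a coroot of $G$. It follows that $I=J\cap\Phi_H$, and that we may take $v=e^0u$. Then \eqref{eq:e0} reads
\begin{equation}\label{eq:chars}
\chi^J_\mu(u)=\chi^I_\mu(v),\qquad\mu\in\Lambda .
\end{equation}

\medskip

(3). We now use the unitarity of $z$. Suppose that every simple root of $H$ is simple for $G$. Then $H$ is a proper standard Levi subgroup, so some nonzero $\mu\in\Lambda^+$ is central in $H$. For this $\mu$ we have $|z^\mu|=1\leq|s^\mu|$ and $\ip{\rho_H-\rho_G}{\mu}<0$. This contradicts \eqref{eq:e0}.

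So some simple root $\beta$ of $H$ is not simple for $G$. By \eqref{eq:height} and Lemma \ref{lem-fpp}, the coroot $\beta^\vee$ has height $2$ and $s^{\beta^\vee}$ is bounded. Thus $\beta^\vee=\alpha_1^\vee+\alpha_2^\vee$ for adjacent roots $\alpha_1,\alpha_2\in J$.

Let $J_0$ be the connected component of $J$ containing them, and put $I_0=I\cap J_0$. The roots $\alpha_1,\alpha_2$ are not both in $\Phi_H$, since $\beta^\vee$ is a simple coroot of $H$. If $J_0$ has type A, then neither is in $\Phi_H$, because the reflection in one of them sends $\beta$ to the other. On the lattice spanned by the coroots of $J_0$, the identity \eqref{eq:chars} reduces to $\chi^{J_0}_\mu(u)=\chi^{I_0}_\mu(v)$. This contradicts Lemma \ref{lem-roots} below.
\end{proof}

\begin{lemma}\label{lem-roots}
Let $J$ be a connected set of simple roots and let $I\subsetneq J$. If $J$ has type A, assume that $|J\setminus I|\geq2$. Then for any $u,v$, the functions $\chi^J_\mu(u)$ and $\chi^I_\mu(v)$ differ on the lattice $\Lambda_J$ spanned by the coroots of $J$.
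\end{lemma}

\begin{proof}
Suppose that both equal $F(\mu)$. Choose a nonzero $\nu\in\Lambda_J$ orthogonal to $I$. The two expressions for $F$ give
\[
F(w\cdot\mu)=\sgn(w)F(\mu)\quad(w\in W_J),\qquad F(\mu+\nu)=v^\nu F(\mu).
\]
Hence $F(\mu+w\nu)=v^\nu F(\mu)$, so $F$ is periodic under the vectors $w\nu-\nu$. Since $J$ is connected, these span a sublattice of finite index. Thus $F$ is a linear combination of characters of $\Lambda_J$ of finite order. The set of characters $\eta$ that occur is nonempty, is stable under $W_J$, and has at most $|W_I|$ elements.

If $\eta$ is trivial on a coroot $\gamma^\vee$, then $\eta(s_\gamma\cdot\mu)=\eta(\mu)$, and the coefficient of $\eta$ equals its own negative. So every $\eta$ that occurs comes from the interior of an alcove. Its stabilizer in $W_J$ therefore has order at most the index of connection $f$ of $J$. We conclude that $[W_J:W_I]\leq f$.

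The orbit $W_J\nu$ spans a space of dimension $|J|$ and has sum zero, so $[W_J:W_I]\geq|J|+1$. Outside type A we have $f<|J|+1$. In type A we have $f=|J|+1$, but $I$ is strictly contained in another proper subset of $J$, so $[W_J:W_I]\geq2(|J|+1)$. Both cases are contradictory.
\end{proof}

\section{Hecke neighbors of closed orbits}\label{sec-orbit}

We return to the global notation. Since $\bG$ is anisotropic, each connected $\Q$-subgroup $\bH$ is reductive, and $\bH(\Q)\backslash\bH(\A)$ is compact. For a tuple $\bw$ of $m^2$ matrices in $M_m(\Z)$, let $\bH_\bw$ be the identity component of its centralizer in $\bG$. Constants in this section may depend on the embedding $\bG\subseteq\SL_m$, but not on $\bw$.

\begin{lemma}\label{lem-primes}
There are a finite set of types and a constant $C$ with the following property. Suppose that $\bH_\bw\neq\bG$ and that the entries of $\bw$ are bounded by $N\geq2$. Then for at least $N$ primes $q_0<q\leq N^C$, the group $\bG$ and a $K_q$-conjugate of $\bH_\bw$ extend to a standard pair over $\Z_q$ of one of these types, with $K_q$ as the group of integral points of $\bG$.
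\end{lemma}

\begin{proof}
First, the groups $\bH_\bw$ fall into finitely many conjugacy classes over $\overline\Q$. Indeed, there are finitely many classes of connected semisimple subgroups \cite{Ri}. Fix the derived group of $\bH_\bw$, and conjugate its connected center into a fixed maximal torus $T'$ of the centralizer of the derived group. The connected center is then the identity component of the stabilizer of $\bw$ in $T'$. It is determined by a subset of the weights of $T'$ on $M_m$.

Choose representatives $\bH_i$ whose maximal tori lie in one maximal torus of $\bG$. All these groups and tori are defined and split over a number field $E_0$. They extend to split reductive group schemes away from finitely many primes. This gives the set of types.

Suppose that $\bH_\bw$ is conjugate to $\bH_i$. By comparison of dimensions, $g\bH_ig^{-1}=\bH_\bw$ holds exactly when $\bH_i$ centralizes $g^{-1}\bw g$. We choose the entries of such a $g\in\bG(\overline\Q)$ one at a time, using elimination of quantifiers. At each step there are two possibilities. Either all but boundedly many values are allowed, and we take a bounded integer. Or the allowed values are roots of a nonzero polynomial, whose coefficients come from a fixed finite list of polynomials in $\bw$ and the earlier entries. So the entries of $g$ are roots of nonzero integer polynomials of bounded degree with coefficients at most $N^{O(1)}$.

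The Galois closure $E$ of $E_0(g)$ has bounded degree and discriminant $|d_E|\leq N^{O(1)}$. For Galois fields of bounded degree, there is $C_1$ such that the number of completely split primes up to $x$ is
\[
\gtrsim |d_E|^{-C_1}\frac{x}{\log x}\qquad\text{whenever }x\geq(2|d_E|)^{C_1};
\]
see \cite{We,TZ}. We discard a fixed finite set of primes, and the $O(\log N)$ primes at which $g$ is not integral. For each remaining split prime, an embedding $E\to\Q_q$ sends $g$ into $K_q$.
\end{proof}

We call these primes \emph{good} for $\bH_\bw$. Increasing $q_0$, we may assume that Theorem \ref{thm-local} holds at all good primes with the same $c$ and $\Xi$. Put
\[
B_q=\bigcup_{\mu\in\Xi}K_q\mu(q)K_q .
\]
The elements of $B_q$ and their inverses have entries in $q^{-C}\Z_q$, for a fixed $C$.

\begin{proposition}\label{prop-mass}
Let $\bH=\bH_\bw\neq\bG$, let $q$ be good for $\bH$, and let $\cN\subseteq G$ be compact. Put
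\[
Z=\bH(\A)\,\cN K_f,\qquad Z_q=ZB_q\setminus Z .
\]
Then every Hecke eigenfunction $\phi$ satisfies
\[
\int_{\bH(\Q)\backslash Z}|\phi|^2\leq\frac{|\Xi|}{c}\int_{\bH(\Q)\backslash Z_q}|\phi|^2 .
\]
The sets $Z_q$ for distinct $q$ are disjoint.
\end{proposition}

\begin{proof}
Write $H_q=\bH(\Q_q)$, so that $Z=Z^q\times H_qK_q$ with $Z^q$ the part away from $q$. An element of $Z_q$ lies outside $H_qK_q$ at $q$, and inside $H_{q'}K_{q'}$ at every other prime $q'>q_0$. This proves disjointness.

Let $R(f)$ denote the action of a Hecke function on $L^2(\bH(\Q)\backslash\bG(\A)/K_q)$, and let $\Pi$ be multiplication by $1_Z$. The range of $\Pi$ is the space of $(H_q\cap K_q)$-fixed vectors in $L^2(\bH(\Q)\backslash(Z^q\times H_q))$. The group $H_q$ acts unitarily on the latter space by right translation, and $\Pi R(f)\Pi$ is the action of $f|_{H_q}$. By the spectral theorem, bounded Borel functions of the unitary parameter $z$ of $H_q$ act on the range of $\Pi$. The operator $\Pi R(f)\Pi$ corresponds to the function $m_z(f)$.

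Let $s$ be the parameter of $\phi$ at $q$, which is unitary. Put $\phi_0=1_Z\phi$ and $\phi_1=1_{Z_q}\phi$. Both are square integrable, since their supports are compact modulo $\bH(\Q)$. For $\mu\in\Xi$, the eigenvalue equation restricted to $Z$ reads
\[
\bigl(P^G_\mu(s)-m_z(\tau_\mu)\bigr)\phi_0=\Pi R(\tau_\mu)\phi_1 .
\]
Partition the unitary parameters $z$ into Borel sets $D_\mu$, $\mu\in\Xi$, on which \eqref{eq:local} holds. Put
\[
g_\mu(z)=\frac{1_{D_\mu}(z)}{P^G_\mu(s)-m_z(\tau_\mu)},\qquad T_\mu=g_\mu\,\Pi R(\tau_\mu).
\]
Then $1_{D_\mu}\phi_0=T_\mu\phi_1$. The operator $T_\mu T_\mu^*$ corresponds to $|g_\mu(z)|^2m_z(\tau_\mu*\tau_\mu^*)$, so its norm is at most $1/c$. Summing $\len{1_{D_\mu}\phi_0}^2\leq c^{-1}\len{\phi_1}^2$ over $\mu$ finishes the proof.
\end{proof}

\section{Estimates for the mass near subvarieties}\label{sec-nc}

\subsection{Reduction to linear subspaces}

Consider the space of functions on $\bG$ given by rational polynomials of degree at most $D$. Its dual is a faithful representation of $\bG$. We identify the dual with $\Q^m$ in such a way that $K_f$ acts by integral matrices, and we use this embedding $\bG\subseteq\SL_m$ in the present section. Let $v_0\in\Q^m$ be evaluation at the identity. Then $Gv_0$ spans $\R^m$, and the polynomials in question are the linear functions of $gv_0$.

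Enlarge $\omega$ so that $\Gamma\omega=G$. For a subspace $U\subseteq\R^m$, put
\[
\cN(U,\eps)=\{g\in\omega:\dist(gv_0,U)\leq\eps\}.
\]

\begin{proposition}\label{prop-linear}
For each $0\leq k<m$ there is $\delta_k>0$ such that
\[
\int_{\cN(U,\eps)}|\phi|^2\lesssim\eps^{\delta_k}
\]
for all $\eps>0$, all subspaces $U$ of dimension $k$, and all Hecke eigenfunctions $\phi$ of norm one.
\end{proposition}

This implies Theorem \ref{thm-nc}. Indeed, let $P_i$ be those polynomials defining $\cN$ that do not vanish identically on $G$, scaled to have norm one. If $g\in\cN$ and every $|P_i(g)|$ exceeds $\eps$, then $\cN$ contains a ball of radius $\gtrsim\eps$ about $g$. So $\cN$ is covered by the sets $\cN(\ker P_i,\eps)$ for some $\eps\asymp\vol(\cN)^{1/\dim G}$.

\subsection{Proof of Proposition \ref{prop-linear}}

We use induction on $k$. For $k=0$ the set is empty when $\eps$ is small. Let $k\geq1$, and let $L$ be a large constant, to be chosen in terms of $\delta_{k-1}$. We may assume that $\eps$ is small in terms of $L$, and that $\cN=\cN(U,\eps)$ is nonempty. The letter $C$ denotes constants that are independent of $L$ and may change from line to line. Matrices carry the operator norm.

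\medskip

(1). We attach a subgroup to $U$. Let $\pi$ be the orthogonal projection onto $U$. For $N\geq1$, let $\cA(N)$ be the $\Q$-span of
\[
\{a\in M_m(\Z):\len{a}\leq N,\ \len{(1-\pi)a\pi}\leq N\eps\}.
\]
These spaces increase with $N$ and have dimension at most $m^2$. So there is $N$ with
\begin{equation}\label{eq:gap}
\cA:=\cA(N)=\cA(N^L),\qquad \eps^{-\eta}\leq N,\qquad N^L\leq\eps^{-1},
\end{equation}
where $\eta=L^{-m^2-1}$. A product $a$ of two generators of $\cA(N)$ satisfies $\len{a}\leq N^2$ and $\len{(1-\pi)a\pi}\leq2N^2\eps$. Hence $\cA$ is an algebra containing $1$.

Call a rational number, matrix or polynomial \emph{small} if its numerators and denominators are at most $N^C$. We use Cramer's rule in two ways. A small linear system of bounded size has a small integral basis of solutions. A small vector in the span of small vectors is a combination of boundedly many of them with small coefficients. In particular, every small $a\in\cA$ satisfies $\len{(1-\pi)a\pi}\leq N^C\eps$.

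The intersection $\tilde\bH=\bG\cap\cA$ is a $\Q$-subgroup. By B\'ezout's theorem, it has boundedly many components. Its identity component $\bH$ is reductive, with Lie algebra $\Lie(\bG)\cap\cA$. Let $\cB\subseteq\cA$ be the algebra generated by $1$ and $\Lie(\bH)$. It is semisimple, since $\Q^m$ is a semisimple $\bH$-module.

Choose a small basis $b_i$ of $\cB$. The dual basis $b_i'$ for the trace form of the regular representation is also small. We have $\sum b_ib_i'=1$, and $\sum b_ixb_i'$ commutes with $\cB$ for every matrix $x$. Both facts can be checked on matrix units over $\overline\Q$. Put
\[
\pi'=\sum_i b_i\pi b_i' .
\]
Since $1-\pi'=\sum b_i(1-\pi)b_i'$, we get
\begin{equation}\label{eq:proj}
\len{\pi'}\leq N^C,\qquad\len{(1-\pi)\pi'}\leq N^C\eps,\qquad\len{(1-\pi')\pi}\leq N^C\eps .
\end{equation}
In particular,
\begin{equation}\label{eq:near}
\len{(1-\pi')gv_0}\leq N^C\eps,\qquad g\in\cN .
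\end{equation}

Choose a tuple $\bw=(w_i)$ of small integral matrices spanning the commutant of $\cB$. Write $\pi'=\sum c_iw_i$ with real coefficients $c_i$. By the double commutant theorem, the centralizer of $\bw$ in $\bG$ is $\bG\cap\cB$. This group lies between $\bH$ and $\tilde\bH$, so $\bH=\bH_\bw$.

We have $\bH\neq\bG$. Otherwise $\pi'$ commutes with $G$. Since $Gv_0$ spans $\R^m$, \eqref{eq:near} then gives $\len{1-\pi'}\leq N^C\eps$. By \eqref{eq:proj}, it follows that $1=\len{1-\pi}\leq N^C\eps$, which is false for large $L$.

\medskip

(2). We propagate the mass. Lemma \ref{lem-primes} gives at least $N$ good primes $q\leq N^C$. Let $Z'$ be the union of the corresponding sets $Z_q$. For $\gamma\in\bH(\Q)\backslash\bG(\Q)$, put
\[
\cN_\gamma=\{y\in\omega:\gamma y\in Z'\},
\]
where $y$ is regarded as an adele with trivial finite part. The map $\cN K_f\to\bH(\Q)\backslash Z$ has fibers of bounded size, and $\bG(\A)=\bG(\Q)\omega K_f$. So Proposition \ref{prop-mass} gives
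\begin{equation}\label{eq:unfold}
N\int_{\cN}|\phi|^2\lesssim\int_{\bH(\Q)\backslash Z'}|\phi|^2\lesssim\sum_\gamma\int_{\cN_\gamma}|\phi|^2 .
\end{equation}

Let $y\in\cN_\gamma$. At the real place we have $\gamma\in\bH(\R)gy^{-1}$ for some $g\in\cN$. At the finite places we have $\gamma\in\bH(\A_f)B_qK_f$ for one of our primes $q$. Since $\bH$ centralizes $\bw$, the rational tuple $\gamma^{-1}\bw\gamma$ is small. This tuple determines the coset $\tilde\bH(\Q)\gamma$. Hence at most $N^C$ of the sets $\cN_\gamma$ are nonempty.

Put $\pi_\gamma=\gamma^{-1}\pi'\gamma$. It is the conjugate of $\pi'$ by $yg^{-1}\in\omega\omega^{-1}$. So \eqref{eq:near} gives
\begin{equation}\label{eq:near2}
\len{(1-\pi_\gamma)yv_0}\leq N^C\eps,\qquad y\in\cN_\gamma .
\end{equation}

\medskip

(3). Suppose that $\cN_{\gamma_1}$ and $\cN_{\gamma_2}$ are nonempty, and that $\gamma_1\gamma_2^{-1}\notin\tilde\bH(\Q)$. We claim that
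\begin{equation}\label{eq:sep}
\len{(1-\pi_{\gamma_1})\pi_{\gamma_2}}\geq N^{L/2}\eps .
\end{equation}
The matrix $\gamma_1\gamma_2^{-1}$ need not be small, so we place it in a subspace that has a small basis. Let $x=(x_i)$ be indeterminates and put $w(x)=\sum x_iw_i$. The entries of
\[
M(x)=\bigl(1-\gamma_1^{-1}w(x)\gamma_1\bigr)\,\gamma_2^{-1}w(x)\gamma_2
\]
are small polynomials of degree at most $2$. Let $\mathcal I$ be their $\Q$-span, and put
\[
\cA'=\{a\in M_m(\Q):\text{all entries of }(1-w(x))\,a\,w(x)\text{ lie in }\mathcal I\}.
\]
We have $(1-w(x))\gamma_1\gamma_2^{-1}w(x)=\gamma_1M(x)\gamma_2^{-1}$, so $\gamma_1\gamma_2^{-1}\in\cA'$.

The space $\cA'$ has a small integral basis. For $a$ in this basis, the entries of $(1-w(x))aw(x)$ are combinations of the entries of $M(x)$ with small coefficients. If \eqref{eq:sep} fails, then setting $x_i=c_i$ gives $\len{(1-\pi')a\pi'}\leq N^{C+L/2}\eps$. By \eqref{eq:proj},
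\[
(1-\pi)a\pi=(1-\pi)(1-\pi')\,a\,\pi'\pi+O(N^C\eps)=O(N^{C+L/2}\eps).
\]
For large $L$, it follows that $\cA'\subseteq\cA(N^L)=\cA$. Then $\gamma_1\gamma_2^{-1}\in\tilde\bH(\Q)$, contrary to assumption. This proves \eqref{eq:sep}.

\medskip

(4). We bound the overlap of two such sets. Write $\pi_{\gamma_2}=g_2\pi'g_2^{-1}$ with $g_2\in\omega\omega^{-1}$. Put $U_2=g_2U$ and $\pi''=g_2\pi\pi'g_2^{-1}$. Then $\pi''$ maps into $U_2$, and $\pi''=\pi_{\gamma_2}+O(N^C\eps)$. By \eqref{eq:sep}, the restriction of $1-\pi_{\gamma_1}$ to $U_2$ has norm at least $N^{L/2-C}\eps$. Let $U'\subseteq U_2$ be the hyperplane orthogonal to a top singular vector of this restriction.

Let $y\in\cN_{\gamma_1}\cap\cN_{\gamma_2}$. By \eqref{eq:near2}, the vector $v=\pi''yv_0\in U_2$ satisfies
\[
\len{v-yv_0}\leq N^C\eps,\qquad\len{(1-\pi_{\gamma_1})v}\leq N^C\eps .
\]
So $v$ lies within $N^{C-L/2}$ of $U'$. As $\eps\leq N^{-L}$, we obtain
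\[
\cN_{\gamma_1}\cap\cN_{\gamma_2}\subseteq\cN(U',N^{C-L/2}),\qquad\dim U'=k-1 .
\]

There are at most $N^C$ such intersections. A point outside all of them lies in at most $[\tilde\bH:\bH]$ of the sets $\cN_\gamma$, and any point lies in at most $N^C$ of them. By \eqref{eq:unfold} and the induction hypothesis,
\[
N\int_{\cN}|\phi|^2\lesssim1+N^{C}N^{(C-L/2)\delta_{k-1}} .
\]
The right side is bounded if $L$ is large enough. By \eqref{eq:gap}, the proposition holds with $\delta_k=\eta$. \qed

\section{Applications to eigenfunctions on locally symmetric spaces}\label{sec-app}

\subsection{Setting}

We may assume that $t$ is large. We regard $\psi$ as a function on $\sS$ or on $G$, and write $\ip{\psi}{u}=\int_G\psi\bar u$. All test functions $u$ are right $K$-invariant and are supported well inside a fixed compact semialgebraic set $\omega=\omega K$. The letters $\delta$ and $c$ denote positive constants that may change from line to line.

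We use two standard facts about semialgebraic sets. By the Tarski--Seidenberg theorem, the members of a semialgebraic family have bounded complexity. Also, if $P$ is a polynomial of bounded degree whose sup-norm on $\omega$ is $\gtrsim1$, then $\{g\in\omega:|P(g)|\leq\eps\}$ has volume $O(\eps^c)$. The same holds on the connected group $K$.

For a $K$-bi-invariant function $f\in C_c(G)$, put
\[
\crH f(\nu)=\int_Gf(g)\varphi_\nu(g)dg,\qquad R(f)u(g)=\int_Gu(gx)f(x)dx .
\]
The operators $R(f)$ commute, and $R(f)\psi=\crH f(\lambda)\psi$. The norm of $R(f)$ on $L^2(\sS)$ is $\sup_\fa|\crH f|$. We use the Paley--Wiener, inversion and Plancherel theorems \cite[Chapter 6]{GV}. The Plancherel density is $O(\Omega_0(\nu))$, and we have $\len{\im\lambda}\leq\len{\rho}$ and $\bar\lambda\in\rW\lambda$; see \cite[Section 3]{DKV79}.

Fix a function $h\geq0$ on $\fa$ with $h(0)=1$ whose Fourier transform is smooth and compactly supported. After a dilation, we have $|h(\nu+\iu\nu')-h(\nu)|\leq1/(2|\rW|)$ whenever $\nu,\nu'\in\fa$ and $\len{\nu'}\leq\len{\rho}$. For $1\leq T\leq t$, define $f_T$ by
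\[
\crH f_T(\nu)=\sum_{s\in\rW}h\Bigl(\frac{s\nu-\re\lambda}{T}\Bigr).
\]
Then $R(f_T)$ is self-adjoint, $f_T$ is supported within $O(1/T)$ of $K$, and
\begin{equation}\label{eq:test}
|\crH f_T(\lambda)|\geq\tfrac12,\qquad\len{f_T}_\infty\lesssim t^n,\qquad\len{f_1}_2^2\lesssim\Omega_0(\lambda).
\end{equation}

\subsection{Non-concentration in phase space}

Fix a real function $b\in C_c^\infty(\fs)$ with $\len{b}_2=1$, and put $b_t(Y)=t^{3n/8}b(t^{3/4}Y)$. We define the wave packet transform
\[
\cW u(g,\xi)=(2\pi)^{-n/2}\int_\fs u(g\exp Y)\,b_t(Y)e^{-\iu\ip{\xi}{Y}}dY,\qquad g\in G,\ \xi\in\fs .
\]
By the Plancherel theorem on $\fs$ and the right invariance of $dg$, it preserves inner products, both on $G$ and on $\Gamma\backslash G$. Let $\mu_\psi$ be the measure $|\cW\psi|^2dg\,d\xi$ on $\omega\times\fs$. Its total mass is $O(1)$.

Fix finitely many homogeneous generators $P$ of the algebra of $K$-invariant polynomials on $\fs$, including $\len{\xi}^2$. Let $\Theta$ be the set of $\xi$ such that
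\[
|P(\xi)-P(\re\lambda)|\leq t^{\deg P-1/8}\quad\text{for each generator }P .
\]
On $\Theta$ we have $\len{\xi}\asymp t$. If $\lambda$ is regular, then $t^{-1}\Theta$ lies in a fixed compact set of regular elements of $\fs$.

\begin{lemma}\label{lem-phase}
Let $\cS\subseteq\omega\times\fs$ be measurable. Suppose that for each $\xi\in\Theta$, the slice $\{g:(g,\xi)\in\cS\}$ lies in a set of bounded complexity and of volume at most $v$. Then
\[
\mu_\psi(\cS)\lesssim v^\delta+t^{-1/4}.
\]
\end{lemma}

\begin{proof}
Let $P$ be a generator of degree $j$. An invariant differential operator with principal symbol $P$ acts on $\psi$ by $P(\re\lambda)+O(t^{j-1})$. In the coordinates $Y\mapsto g\exp(Y)K$, this operator differs from $P(-\iu\partial_Y)$ by terms of order $j$ with coefficients $O(\len{Y})$, and by terms of lower order. The derivatives of $\psi$ of order $i$ have $L^2$ norm $O(t^i)$, while each derivative of $b_t$ costs $t^{3/4}$. Hence
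\[
\int|P(\xi)-P(\re\lambda)|^2d\mu_\psi\lesssim t^{2j-1/2}.
\]
It follows that the region $\xi\notin\Theta$ has measure $O(t^{-1/4})$.

For each $\xi$, the function $\cW\psi(\cdot,\xi)$ is a Hecke eigenfunction on $\Gamma\backslash G$. We apply Theorem \ref{thm-nc} to it and integrate over $\xi\in\Theta$.
\end{proof}

The next proposition shows that $\psi$ is nearly orthogonal to superpositions of radial functions whose centers lie in a small set.

\begin{proposition}\label{prop-radial}
Let $\Sigma\subseteq\sS$ and $\ell$ be as in one of the following cases.
\begin{enumerate}
\item $\Sigma$ is a ball of radius $\ell\in[t^{-1},1]$.
\item $\Sigma$ is a unit ball in a maximal flat, $\ell=t^{-1}$, $n>2r$, and $\lambda$ is regular.
\end{enumerate}
Let $f$ be smooth, $K$-bi-invariant and supported in a fixed compact set. Let $\varsigma$ be a complex measure on $\Sigma$, and put $u(g)=\int f(x^{-1}g)\,d\varsigma(x)$. Then for every $j$,
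\[
|\ip{\psi}{u}|\lesssim_j\ell^{\delta}\len{u}_2+t^{-j}\len{f}_\infty\len{\varsigma}.
\]
\end{proposition}

\begin{proof}
After translation by $\Gamma$, the set $\Sigma$ lies in a fixed compact set. Let $\cS$ be the set of $(g,\xi)\in\omega\times\fs$ such that either $\xi\notin\Theta$, or
\begin{equation}\label{eq:moment}
\len{\pr_\fk\Ad(x^{-1}g)\xi}\leq t^{7/8}\quad\text{for some }xK\in\Sigma .
\end{equation}

Let $(g,\xi)\notin\cS$ and $xK\in\Sigma$. For $V\in\fk$, the Killing field generated by $\Ad(x)V$ annihilates $f(x^{-1}\,\cdot)$. The derivative of the phase $\ip{\xi}{Y}$ along this field at $Y=0$ is the Killing pairing of $V$ with $\Ad(x^{-1}g)\xi$. For a suitable unit vector $V$, this derivative is $\gtrsim t^{7/8}$. It varies by $O(t^{1/4})$ on the support of $b_t$. So each integration by parts along the field gains $t^{-1/8}$. Thus $\cW u=O_j(t^{-j}\len{f}_\infty\len{\varsigma})$ outside $\cS$, and the complement of $\cS$ has volume $O(t^n)$.

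The contribution of $\cS$ to $\ip{\psi}{u}=\iint\cW\psi\,\overline{\cW u}$ is at most $\mu_\psi(\cS)^{1/2}\len{u}_2$. By Lemma \ref{lem-phase}, it remains to cover each slice with $\xi\in\Theta$ by a set of bounded complexity and of volume $O(\ell^c)$.

In case (1), let $x_0K$ be the center of $\Sigma$. Then \eqref{eq:moment} implies
\[
\len{\xi}^{-2}\len{\pr_\fk\Ad(x_0^{-1}g)\xi}^2\lesssim(\ell+t^{-1/8})^2 .
\]
The left side is a polynomial in $g$. It is nonzero because $[\fs,\xi]\neq0$, and it ranges over a compact family. So this sublevel set has volume $O(\ell^c)$.

In case (2), write $\xi=\Ad(k_0)\xi_0$ with $\xi_0\in\fa$, and write $x^{-1}gk_0=kn'a\in KNA$. The left side of \eqref{eq:moment} is comparable to $\len{\Ad(n')\xi_0-\xi_0}$. By regularity, this is comparable to $t\dist(n',e)$. If the flat is $x_0AK$, the slice therefore lies within $O(t^{-1/8})$ of a bounded part of $x_0AKAk_0^{-1}$. This semialgebraic set has dimension at most $\dim K+2r<\dim G$. So its neighborhood has volume $O(t^{-1/8})$.
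\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sup}]
For $u(g)=\overline{f_1(x^{-1}g)}$ we have $\ip{\psi}{u}=\crH f_1(\lambda)\psi(x)$. Apply Proposition \ref{prop-radial}(1) with $\ell=t^{-1}$ and a point mass $\varsigma$, and use \eqref{eq:test}.
\end{proof}

\subsection{Preparations for regular parameters}

From now on, $\sS$ is irreducible and $\lambda$ is regular. Since $\bar\lambda\in\rW\lambda$ and $t$ is large, $\lambda$ is real. It suffices to argue along an arbitrary sequence of forms with $t\to\infty$. We write $x\lessapprox y$ for $x\leq t^{o(1)}y$, and $x\approx y$ when $x\lessapprox y\lessapprox x$.

We need two estimates from \cite[Theorems 1.3 and 1.5]{M1}; see also \cite[Theorem 9.1]{DKV83}. Let $\nu/t$ lie in a compact set of regular elements of $\fa$, and let $H\in\fa$ be bounded. Then
\begin{equation}\label{eq:sph1}
|\varphi_\nu(\exp H)|\lesssim\prod_{\alpha\in\Delta^+}(1+t|\alpha(H)|)^{-m_\alpha/2}.
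\end{equation}
If moreover $\alpha(H)\gtrapprox1$ for all $\alpha\in\Delta^+$, then
\begin{equation}\label{eq:sph2}
\varphi_\nu(\exp H)=\prod_{\alpha\in\Delta^+}(\sinh\alpha(H))^{-m_\alpha/2}\sum_{s\in\rW}c_s(\nu)e^{\iu\ip{s\nu}{H}}+O(t^{-d/2-1+o(1)}),
\end{equation}
where $c_s(\nu)=O(t^{-d/2})$.

Put $F=f_1*f_1$, and let $\alpha_1,\dots,\alpha_r$ be the simple roots. Smooth dyadic partitions in the variables $t^{-1}+\alpha_i(H)$ on the positive chamber give a decomposition $F=\sum_{\bl}F_{\bl}$ into $O(\log^rt)$ bi-invariant pieces. Here $\bl=(\ell_1,\dots,\ell_r)$ with $t^{-1}\leq\ell_i\lesssim1$, and $t^{-1}+\alpha_i(H)\asymp\ell_i$ on the support of $F_{\bl}$. For $\alpha\in\Delta^+$, let $\ell_\alpha$ be the largest $\ell_i$ for which $\alpha_i$ occurs in $\alpha$. Put
\[
V_{\bl}=\prod_{i=1}^r\ell_i,\qquad J_{\bl}=\prod_{\alpha\in\Delta^+}\ell_\alpha^{m_\alpha}.
\]

Choose $T=t^{1-o(1)}$ so that $\crH f_T(\nu)=O(t^{-10n})$ outside a set on which $\nu$ is within $o(t)$ of $\rW\lambda$. This is possible because $h$ decays rapidly. Put $Q=R(f_T)$. Then $f_T$ is supported within $t^{-1+o(1)}$ of $K$, and $\len{f_T}_1\lessapprox1$.

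The following bounds are essentially those of \cite{M1}.

\begin{lemma}\label{lem-dyadic}
We have
\[
\len{F_{\bl}}_\infty\lesssim t^{d/2}J_{\bl}^{-1/2},\qquad
\len{Q^2R(F_{\bl})}_{L^2(\sS)\to L^2(\sS)}\lesssim V_{\bl},\qquad
V_{\bl}^{\,d}\leq\frac{\min\ell_i}{\max\ell_i}\,J_{\bl}^{\,r}.
\]
\end{lemma}

\begin{proof}
The first bound follows from the inversion formula and \eqref{eq:sph1}. The support of $F_{\bl}$ has volume $O(V_{\bl}J_{\bl})$. So \eqref{eq:sph1} also gives $|\crH F_{\bl}(\nu)|\lesssim V_{\bl}$ when $\nu$ is within $o(t)$ of $\rW\lambda$. For other $\nu$ the factor $\crH f_T(\nu)^2$ is negligible. This proves the second bound.

For a set $I$ of simple roots, let $d(I)$ be the sum of $m_\alpha$ over the positive roots in the span of $I$. The quadratic form $\sum m_\alpha\ip{\alpha}{H}^2/\len{\alpha}^2$ is $\rW$-invariant and has trace $d$. By irreducibility, it equals $(d/r)\len{H}^2$. If $I$ is nonempty and proper, then some root outside the span of $I$ is not orthogonal to $I$. Taking the trace on this span gives $(d/r)|I|>d(I)$, so $d|I|-r\,d(I)\geq1$.

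The third bound is homogeneous, so we may assume that $\max\ell_i=1$. With $I_x=\{\alpha_i:\ell_i<e^{-x}\}$, we have
\[
\log\frac{J_{\bl}^{\,r}}{V_{\bl}^{\,d}}=\int_0^\infty\bigl(d|I_x|-r\,d(I_x)\bigr)dx\geq-\log\min\ell_i .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-flat}]
An irreducible space with $n>2$ has $n>2r$. Let $v\in L^{p'}(\sE)$ have norm one, and let $u$ be the result of applying $R(f_1)$ to the measure $v\,dx$ on $\sE$. By Young's inequality on $A$ and Lemma \ref{lem-dyadic},
\[
\len{u}_2^2\lesssim\len{F}_{L^{p/2}(A)}\lessapprox\max_{\bl}\,t^{d/2}V_{\bl}^{\,2/p-d/(2r)}\lesssim\max(t^{d/2},t^{d-2r/p}).
\]
By \eqref{eq:test}, we have $|\int_\sE\psi\bar v|\lesssim|\ip{\psi}{u}|$. Now apply Proposition \ref{prop-radial}(2).
\end{proof}

The same argument bounds the mass of a ball.

\begin{lemma}\label{lem-ball}
If $\Sigma\subseteq\sS$ is a ball of radius $\ell\in[t^{-1},1]$, then $\len{\psi}_{L^2(\Sigma)}^2\lessapprox\ell^{r+\delta}$.
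\end{lemma}

\begin{proof}
Put $v=1_\Sigma\psi$ and $u=R(f_1)Qv$. The function $Qv$ is supported in a ball of radius $\lessapprox\ell$. So only the terms with all $\ell_i\lessapprox\ell$ contribute to
\[
\len{u}_2^2=\sum_{\bl}\ip{R(F_{\bl})Qv}{Qv}.
\]
Lemma \ref{lem-dyadic} gives $\len{u}_2^2\lessapprox\ell^r\len{v}_2^2$. By Proposition \ref{prop-radial}(1),
\[
\len{v}_2^2=\ip{\psi}{v}\lesssim|\ip{\psi}{u}|\lessapprox\ell^{r/2+\delta}\len{v}_2+t^{-10n},
\]
and the lemma follows.
\end{proof}

Lemma \ref{lem-ball} gains nothing when $\ell\approx1$. At that scale we use the oscillation of the spherical functions.

\begin{proposition}\label{prop-osc}
Suppose that $\ell_i\approx1$ for all $i$. Let $v$ be supported in a fixed compact subset of $\sS$, with $\len{v}_1\lessapprox1$. Suppose also that there is $c>0$ such that the integral of $|v|$ over the $t^{-1/40}$-neighborhood of any maximal flat is at most $t^{-c}$. Put $u=t^{-d/2}R(F_{\bl})v$. Then
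\[
\int_\sS|\psi u|^2\lesssim t^{-\delta}.
\]
\end{proposition}

\begin{proof}
By the inversion formula and \eqref{eq:sph2}, on the positive chamber we have
\[
t^{-d/2}F_{\bl}(\exp H)=\sum_{s\in\rW}a_s(H)e^{-\iu\ip{s\lambda}{H}}+O(t^{-1/2}).
\]
Here $\len{a_s}_{C^1}\lessapprox1$, and $a_s$ is supported where $\alpha_i(H)\asymp\ell_i$ for all $i$.

Write $g^{-1}y=k_1\exp(H)k_2$, with $H$ in or near this region. The element $\exp(-Y)g^{-1}y$ has Cartan projection
\[
H-\pr_\fa\Ad(k_1^{-1})Y+O(t^{o(1)}\len{Y}^2).
\]
Put $\eta_s(g,y)=\Ad(k_1)s\lambda$. For $Y$ in the support of $b_t$, we obtain
\[
u(g\exp Y)=\sum_{s\in\rW}\int A_s(g,y)\,e^{\iu\ip{\eta_s(g,y)}{Y}}v(y)\,dy+O(t^{-1/2+o(1)}),
\]
where $|A_s|\lessapprox1$. The integral is over those $y$ for which $H$ is regular.

We have $\int|\psi u|^2=\iint|\psi u|^2(g\exp Y)\,b_t(Y)^2\,dY\,dg$. We separate the terms $s\in\rW$ by the Cauchy--Schwarz inequality and expand the square. This gives
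\begin{equation}\label{eq:expand}
\int|\psi u|^2\lessapprox t^{-1}+\sum_{s\in\rW}\iint|v(y)v(y')|\int_\omega|I(g,\zeta)|\,dg\,dy\,dy',
\end{equation}
where $\zeta=\eta_s(g,y)-\eta_s(g,y')$ and
\[
I(g,\zeta)=\int_\fs|\psi(g\exp Y)|^2b_t(Y)^2e^{\iu\ip{\zeta}{Y}}dY=\int_\fs\cW\psi(g,\xi)\overline{\cW\psi(g,\xi+\zeta)}\,d\xi .
\]
We divide the integral in \eqref{eq:expand} into two parts.

First suppose that $\len{\zeta}\leq t^{31/32}$. Since $\lambda$ is regular, the elements $k_1$ attached to $y$ and $y'$ agree up to $O(t^{-1/32})$ modulo the centralizer of $\fa$ in $K$. So, for fixed $g$ and $y$, the point $y'K$ lies within $O(t^{-1/32})$ of the flat $gk_1AK$. We use $|I(g,\zeta)|\leq I(g,0)$ and integrate over $y'$ first. Since $\int_\omega I(g,0)dg\lesssim1$, this part is $\lessapprox t^{-c}$.

Now fix $y,y'$ and consider those $g$ for which $\len{\zeta}>t^{31/32}$. By the Cauchy--Schwarz inequality and Lemma \ref{lem-phase}, the region where $\xi$ or $\xi+\zeta$ lies outside $\Theta$ contributes $O(t^{-1/8})$ to $\int|I|\,dg$. The rest contributes $O(\mu_\psi(\cS)^{1/2})$, where
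\[
\cS=\Bigl\{(g,\xi):\len{\zeta}>t^{31/32},\ \bigl|2\ip{\xi}{\zeta}+\len{\zeta}^2\bigr|\leq2t^{15/8}\Bigr\}.
\]
The vector $\zeta$ is a semialgebraic function of $(g,y,y',\lambda)$, so the slices of $\cS$ have bounded complexity.

Replacing $g$ by $gk$ replaces $\zeta$ by $\Ad(k^{-1})\zeta$. Thus $(gk,\xi)\in\cS$ requires
\[
\Bigl|1+\frac{2\ip{\Ad(k)\xi}{\zeta}}{\len{\zeta}^2}\Bigr|\leq2t^{-1/16}.
\]
As $\fs$ has no nonzero $K$-fixed vector, the polynomial in $k$ on the left has mean value $1$. So the inequality holds on a subset of $K$ of measure $O(t^{-\delta})$. By Fubini's theorem, each slice of $\cS$ has volume $O(t^{-\delta})$. Lemma \ref{lem-phase} now gives a power saving for $\mu_\psi(\cS)$, uniformly in $y$ and $y'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-Lp}}

The function $\sigma$ is affine in $1/p$ on either side of $p_c$. By H\"older's inequality and Theorem \ref{thm-sup}, it suffices to treat $p=p_c=2+4r/d$. Here $p\,\sigma(p)=r$.

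Suppose that the theorem fails. Then $\len{\psi}_p^p\gtrapprox t^r$ along a sequence with $t\to\infty$. Fix a ball in $\sS$ that covers $\sX$. By dyadic decomposition, there is $z\geq1$ such that the part $E$ of this ball on which $z\leq|\psi|<2z$ satisfies $\int_E|\psi|^p\gtrapprox t^r$. Put
\[
u=1_E\psi,\qquad M=\len{u}_2^2,
\]
and define $\ell_0$ by $z^2=(t/\ell_0)^{d/2}$. Since $z^{p-2}=(t/\ell_0)^r$, we have
\begin{equation}\label{eq:M0}
M\gtrapprox\ell_0^{\,r}.
\end{equation}

By \eqref{eq:test}, we have $M=\ip{\psi}{u}\lesssim\len{R(f_1)Qu}_2$. Hence, for some $\bl$,
\begin{equation}\label{eq:M1}
M^2\lessapprox|\ip{R(F_{\bl})Q^2u}{u}| .
\end{equation}
Put $\ell=\max\ell_i$. We estimate the right side in two ways. The operator bound in Lemma \ref{lem-dyadic} gives
\begin{equation}\label{eq:M2}
M\lessapprox V_{\bl}.
\end{equation}
Next, the kernel of $R(F_{\bl})Q^2$ is $\lessapprox t^{d/2}J_{\bl}^{-1/2}$ and is supported at distances $\lessapprox\ell$. Also $|u|\leq|u|^2/z$. So Lemma \ref{lem-ball} gives
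\begin{equation}\label{eq:M3}
M\lessapprox\ell_0^{\,d/2}J_{\bl}^{-1/2}\min(M,\ell^{r+\delta}).
\end{equation}

The first term of the minimum shows that $J_{\bl}\lessapprox\ell_0^{\,d}$. Combining this with \eqref{eq:M0}, \eqref{eq:M2} and Lemma \ref{lem-dyadic}, we get
\[
J_{\bl}^{\,r}\lessapprox\ell_0^{\,rd}\lessapprox M^d\lessapprox V_{\bl}^{\,d}\leq\frac{\min\ell_i}{\ell}\,J_{\bl}^{\,r}.
\]
Therefore $\ell_i\approx\ell\approx\ell_0$ for all $i$, and $M\approx\ell^r$. The second term of the minimum in \eqref{eq:M3} now gives $\ell^r\lessapprox\ell^{r+\delta}$. We conclude that
\[
\ell_i\approx1\ \text{ for all }i,\qquad M\approx1,\qquad z\approx t^{d/4},\qquad\vol(E)\approx t^{-d/2}.
\]

Put $v=t^{d/4}Q^2u$. We have $t^{d/4}|u|\lessapprox|\psi|^2$, so $\len{v}_1\lessapprox1$. The operator $Q^2$ moves supports by at most $t^{-1+o(1)}$. So Theorem \ref{thm-nc} shows that $|v|$ has integral at most $t^{-c}$ over the $t^{-1/40}$-neighborhood of any maximal flat. Thus Proposition \ref{prop-osc} applies to $v$. By \eqref{eq:M1} and the Cauchy--Schwarz inequality,
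\[
1\lessapprox\vol(E)\int_\sS\bigl|\psi\,R(F_{\bl})Q^2u\bigr|^2\approx\int_\sS\bigl|\psi\,t^{-d/2}R(F_{\bl})v\bigr|^2\lesssim t^{-\delta}.
\]
This contradiction completes the proof. \qed

\end{document}
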